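\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.0in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Effective Collapsing with Bounded Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the critical injectivity radius in the collapsing theory of Cheeger and Gromov is at least $n^{-O(n)}$. In a complete Riemannian $n$-manifold with $|\sec|\le 1$, the region where the injectivity radius lies below this threshold carries an F-structure of positive rank, and a nilpotent Killing structure of positive rank for a nearby metric. No explicit threshold appears to have been known, and for almost flat manifolds the constant of Buser and Karcher is triple exponential in dimension.

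On the frame bundle our bounds are polynomial in dimension. We obtain the orbits directly as solutions of an elliptic equation, so that no limit spaces are taken and no local fibrations are glued.
\end{abstract}

\maketitle

\section{Introduction}
In 1978, Gromov \cite{Gro78} proved that a closed Riemannian manifold for which $|\sec|\cdot\mathrm{diam}^2$ is small enough is finitely covered by a nilmanifold, and Ruh \cite{Ruh82} then showed that it is an infranilmanifold. Cheeger and Gromov \cite{CG86, CG90}, Fukaya \cite{Fuk87, Fuk88}, and Cheeger, Fukaya, and Gromov \cite{CFG92} built from this a structure theory for all manifolds with bounded curvature and small injectivity radius. Its basic statement \cite{CG90} is that the thin part of such a manifold carries compatible local torus actions (see Section~\ref{s:not} for definitions).

\begin{theorem}[Cheeger--Gromov]\label{t:CG}
For each $n$ there is $\eps(n)>0$ with the following property. In a complete Riemannian $n$-manifold with $|\sec|\le 1$, some open set containing all points of injectivity radius at most $\eps(n)$ carries an F-structure of positive rank.
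\end{theorem}

The number $\eps(n)$ is known as the \emph{critical injectivity radius} \cite{Ron02}. It is a true threshold, since by \cite{CG86} a closed manifold with an F-structure of positive rank has metrics with $|\sec|\le1$ whose injectivity radius is everywhere as small as one likes. In \cite{CFG92} the tori are enlarged to nilpotent groups, which account for all of the collapsed directions and act by isometries of a nearby metric.

This paper concerns the size of $\eps(n)$. The proofs in \cite{CG90, CFG92} do not supply a value, and we know of no explicit lower bound in the literature. Explicit constants are available in the special case in which the entire manifold is small. There Gromov \cite{Gro78} used a tower of exponentials of height about $200$, remarking that the true value is unknown, and Buser and Karcher \cite{BK81} improved this to $\exp(-\exp(\exp n^2))$. Guzhvina \cite{Guz08} showed that the almost flat constant must decay at least like $n^{-2}$.

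\subsection{Separation of scales and previous work}
The usual route to a structure theorem has three stages.
\begin{itemize}
\item[(i)] Near each point, find a scale at which the manifold is very close to a model.
\item[(ii)] Transplant the symmetry of the model to the manifold.
\item[(iii)] Perturb the resulting local structures, one chart after another, until they agree.
\end{itemize}
The first stage requires a gap between the collapsed and the uncollapsed directions, and such gaps are expensive.

\begin{example}\label{e:scales}
Consider the product of $n$ circles of lengths $\lambda_i=2^{-2^{n-i}}$. Its injectivity radius is double exponentially small and its diameter is comparable to $1$. There is nevertheless no $m$ with $\lambda_m\le\lambda_{m+1}^3$. An argument that asks the fibre to be smaller than the cube of the injectivity radius of the base therefore says nothing about this manifold.
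\end{example}

The third stage is expensive as well. A covering by balls typically has multiplicity exponential in the dimension, and a constant factor lost at each overlap compounds to a double exponential.

The closest earlier work to ours is that of Ghanaat, Min-Oo, and Ruh \cite{GMR90}, who describe the neighbourhood of a point by means of the canonical parallelism of the frame bundle, and that of Ghanaat \cite{Gha89, Gha91} on almost flat manifolds. The constant in \cite{Gha91} is effective, but no bound is given. Rong's more recent proof of the almost flat theorem \cite{Ron19} uses compactness and induction on the dimension. Viaclovsky and Wang \cite{VW26} extract estimates from the proof in \cite{CFG92} for collapsing sequences in a fixed dimension.

\subsection{Statement of the main theorems}
Our main result is the following.

\begin{theorem}\label{t:main}
There is an absolute constant $C$ such that the following holds. Let $n\ge2$, $\delta\in(0,1/10)$, and
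\[\eps=(\delta/n)^{Cn}.\]
Let $(M,g)$ be a complete Riemannian $n$-manifold with $|\sec|\le1$. Then there are a metric $g'$ on $M$ and a nilpotent Killing structure for $g'$ with the following properties.
\begin{itemize}
\item[(i)] We have $(1-\delta)g\le g'\le(1+\delta)g$. The curvature of $g'$ and each of its covariant derivatives are bounded in terms of $n$, $\delta$, and the order of the derivative.
\item[(ii)] Every orbit has diameter at most $\delta$.
\item[(iii)] Every closed curve at a point $x$ of length at most $2\eps$ has an iterate which is homotopic into the orbit of $x$ through closed curves at $x$ of length at most $\delta$.
\item[(iv)] An open set containing $\{x:\inj_g(x)\le\eps\}$ carries an F-structure of positive rank, whose generating vector fields belong to the nilpotent Killing structure.
\end{itemize}
\end{theorem}

In particular one may take $\eps(n)=n^{-O(n)}$ in Theorem~\ref{t:CG}. Combining this with the collapsing theorem of \cite{CG86} quoted above, and with the theorem of Paternain and Petean \cite{PP03} that a closed manifold with an F-structure has zero minimal entropy, gives the following.

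\begin{corollary}
There is an absolute constant $C$ such that a closed $n$-manifold with $|\sec|\le1$ and injectivity radius at most $n^{-Cn}$ at every point collapses with bounded curvature and has zero minimal entropy.
\end{corollary}

We deduce Theorem~\ref{t:main} from a statement about manifolds with a coframe $\omega$ whose exterior derivative is bounded. Here the dependence on the dimension is polynomial. We write $T$ for $d\omega$ expressed in the coframe. A \emph{loop} is a closed integral curve of a vector field on which the coframe is constant, and $X_z$ is the local vector field tangent to the loops near a given loop $z$.

\begin{theorem}\label{t:framed}
There is an absolute constant $C_0$ such that the following holds. Let $d\ge2$ and $0<r\le d^{-C_0}$, and let $(P,\omega)$ be a framed $d$-manifold with $\|T\|\le1$. Then there are a coframe $\omega'$, an open cover $W_0,\dots,W_d$ of $P$, and on each $W_j$ a locally constant sheaf $\fn_j$ of nilpotent Lie algebras of vector fields preserving $\omega'$, with the following properties.
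\begin{itemize}
\item[(i)] We have $|\omega'-\omega|\le d^{O(1)}r|\omega|$ and $\|T'\|\le1+d^{O(1)}r$.
\item[(ii)] The orbits of $\fn_j$ are embedded compact nilmanifolds in $W_j$ of diameter $O(dr)$. If $i<j$ then $\fn_i\subseteq\fn_j$ on $W_i\cap W_j$.
\item[(iii)] If $z$ is a loop of $\omega'$ of length at most $r$ at a point of $W_j$, then $X_z$ is a local section of $\fn_j$.
\item[(iv)] A diffeomorphism $f$ with $f^*\omega=R\omega$, for a constant orthogonal map $R$, satisfies $f^*\omega'=R\omega'$ and preserves each $W_j$ and $\fn_j$. If the flow of a constant vector field consists of such diffeomorphisms, then $\omega'$ and $\omega$ agree on that field.
\end{itemize}
\end{theorem}

If $P$ is connected with diameter at most $r/10$, the loops in (iii) span the tangent space, so $P$ is a single orbit. Thus Ghanaat's theorem \cite{Gha89} that such a manifold is a nilmanifold holds with a polynomial constant.

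\begin{remark}
Theorem~\ref{t:main} does not quantify every assertion of \cite{CFG92}. We do not claim that $g'$ is $C^1$-close to $g$, we do not make the curvature bounds in (i) explicit, and we prove (iii) in place of $(\rho,k)$-roundness. We also do not know whether $\eps(n)$ has to be exponentially small. The only exponential loss in the proof is one application of Dirichlet's approximation theorem.
\end{remark}

\subsection{Discussion of the proof}
Following Fukaya \cite{Fuk88} and \cite{GMR90}, we work on the frame bundle. Call a map $\varphi$ from a nilmanifold to $P$ \emph{balanced} if $\varphi^*\omega$ is divergence free for the left-invariant metric defined by its own mean. A divergence always has mean zero, and as a result this equation is unobstructed: each small solution lies in a family with exactly one member based at each nearby point. Small solutions also obey an estimate which does not depend on how they were found. We use these facts as follows.
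\begin{itemize}
\item We move a balanced map around the shortest loop that it misses. The mapping torus is again a nilmanifold, and we balance it. Balancing resets the error, so the estimates do not deteriorate as the dimension of the nilmanifold grows.
\item The end product, the \emph{$a$-leaf}, is determined by the loops of length at most $a$. Its dimension jumps at most $d$ times as $a$ varies, like the span of the short vectors of a lattice. Since it is canonical, a window of relative width about $1/d$ without a jump is all the separation of scales we need.
\item We average $\omega$ over the leaves, largest leaves first. Where $\omega$ is already invariant under a large leaf, averaging over a smaller one does nothing. No gluing is therefore required.
\end{itemize}
Several ingredients are borrowed. The choice of a shortest new loop and the commutator estimate go back to \cite{Gro78, BK81}, and averaging over nilpotent orbits to \cite{CFG92}. Elliptic deformation of an approximate Maurer--Cartan form is the method of Ruh \cite{Ruh82}, and our continuity argument is modelled on Uhlenbeck's for Coulomb gauges \cite{Uhl82}. Hamilton \cite{Ham97} used canonical harmonic parametrizations to make overlapping necks agree.

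\subsection{Organization of the paper}
Section~\ref{s:not} fixes notation. Section~\ref{s:bal} develops balanced maps and Section~\ref{s:leaves} constructs the leaves. Theorem~\ref{t:framed} is proved in Section~\ref{s:framed} and Theorem~\ref{t:main} in Section~\ref{s:riem}. Appendix~\ref{s:aux} contains elementary facts on loops and a heat kernel estimate.

\section{Notation and conventions}\label{s:not}
Let $V$ be a Euclidean space of dimension $d\ge2$. Norms of linear and bilinear maps are operator norms, and $\|\cdot\|$ denotes the supremum of the pointwise norm. Paths are piecewise smooth and are concatenated from left to right.

\begin{definition}[Framed manifold]
A \emph{coframe} on $P$ is a smooth $V$-valued $1$-form $\omega$ which is an isomorphism on each tangent space. We call $(P,\omega)$ a \emph{framed manifold} if the metric $|u|=|\omega(u)|$ is complete. Define $T$ by $d\omega(u,u')=T(\omega(u),\omega(u'))$. A vector field is \emph{constant} if $\omega$ is constant on it, and $\exp_p(v)$ is the time one flow from $p$ of the constant field with value $v$.
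\end{definition}

For a map $f(s,t)$ into $P$ we have
\begin{equation}\label{e:var}
\partial_s\,\omega(\partial_tf)-\partial_t\,\omega(\partial_sf)=T(\omega(\partial_sf),\omega(\partial_tf)).
\end{equation}

\begin{definition}[Loops]
A path $\beta$ from $p$ of small length lifts under $\exp_p$ to a path in $V$ starting at $0$. We write $[\beta]$ for the endpoint of the lift, and call paths with the same $[\beta]$ \emph{equivalent}. We identify $v\in V$ with the path $\exp_p(tv)$, $0\le t\le1$. A \emph{loop} at $p$ is a vector $z$ with $\exp_p(z)=p$. A small loop continues uniquely to a loop $z^\beta$ as $p$ moves along a path $\beta$. Near $p$, the vector field $X_z$ is defined by requiring that $\omega(X_z)$ be the continuation of $z$.
\end{definition}

These notions are justified in Lemma~\ref{l:loops}.

A \emph{nilmanifold} is a quotient $X=\Gamma\bs G$ of a simply connected nilpotent Lie group by a lattice, with base point $e$ and Haar probability measure. Elements of $\fg$ are regarded as left-invariant vector fields on $X$, and $Yf$ has mean zero for all $Y\in\fg$. We use one letter for a homomorphism and its differential. We use the following facts of Mal'cev \cite[Chapter II]{Rag72}: a homomorphism from $\Gamma$ to a simply connected nilpotent Lie group extends to $G$, and $\Gamma$ projects to a lattice in $G/[G,G]$.

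\begin{definition}[Regular and balanced maps]
Let $\varphi\colon X\to P$ be smooth. We also regard it as a $\Gamma$-invariant map on $G$, and say that it is \emph{based} at $\varphi(e)$. For $Y\in\fg$ put
\[\alpha(Y)=\omega(d\varphi(Y)),\qquad AY=\int_X\alpha(Y).\]
Suppose that $A$ is injective. Give $\fg$ the norm $|Y|=|AY|$, and $X$ the corresponding metric. For $\beta\colon X\to\mathrm{Hom}(\fg,V)$ put $\dv\beta=\sum_iY_i\beta(Y_i)$, where $(Y_i)$ is an orthonormal basis of $\fg$. We call $\varphi$ \emph{$\eta$-regular} if $\|\alpha-A\|\le\eta$, and \emph{balanced} if $\dv\alpha=0$.
\end{definition}

Let $\tau(h)=\sigma(h)y$, where $\sigma$ is an isomorphism onto $G$ taking a lattice into $\Gamma$ and $y\in G$. In left-invariant frames $\tau$ has the constant differential $U=\Ad(y^{-1})\sigma$. Hence $\varphi\circ\tau$ has mean $AU$, and it is $\eta$-regular or balanced whenever $\varphi$ is.

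\begin{definition}[Nilpotent Killing structure]\label{d:N}
A \emph{nilpotent Killing structure} on $(M,g')$ is given by a finite open cover $(M_j)$ and locally constant sheaves $\fn_j$ of nilpotent Lie algebras of Killing fields on $M_j$, with $\fn_i\subseteq\fn_j$ on $M_i\cap M_j$ for $i<j$. Each orbit of $\fn_j$ must be a compact submanifold of $M_j$. It must also have an invariant neighbourhood on whose universal cover $\fn_j$ integrates to a group of isometries containing a finite index subgroup of the deck group. The \emph{orbit} of $x$ is its $\fn_j$-orbit for the largest $j$ with $x\in M_j$.
\end{definition}

The sheaf considered in \cite{CFG92} is the union of the $\fn_j$. We describe F-structures by an atlas in the same way, as in \cite{CG90}.

\begin{definition}[F-structure]\label{d:F}
An \emph{F-structure} is given by an open cover, a finite normal covering space of each of its members, and on each of these a torus action with finite kernel which is normalized by the deck group. The intersection of two members must be invariant under both actions, and on it the generating vector fields of one action must be among those of the other. The structure has \emph{positive rank} if none of the actions has a fixed point.
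\end{definition}

\subsection{Asymptotic notation and parameters}
Constants in $O(\cdot)$ are absolute, and $O^*(t)$ denotes a quantity of size at most $d^{O(1)}t$. We let $c>0$ be a small absolute constant. The parameter $r$ satisfies $r\le d^{-C_0}$, where $C_0$ is chosen last. Every quantity $O^*(r)$ which occurs is therefore smaller than any fixed negative power of $d$ that we need. A path is \emph{short} if its length is $O^*(r)$.

\section{Balanced maps}\label{s:bal}
In this section and the next, $(P,\omega)$ is a framed manifold with $\|T\|\le2$. In this section every regular map is assumed to give $X$ diameter $O^*(r)$. We prove the following three lemmas.

\begin{lemma}[Regularity]\label{l:reg}
A balanced $1/2$-regular map is $O^*(r)$-regular.
\end{lemma}

\begin{lemma}[Uniqueness]\label{l:unique}
Let $\varphi_0,\varphi_1\colon X\to P$ be balanced and $1/2$-regular. Suppose that $\varphi_1=\exp_{\varphi_0}(\xi)$ for a smooth $\xi\colon X\to V$ with $\xi(e)=0$ and $\|\xi\|=O^*(r)$. Then $\varphi_0=\varphi_1$.
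\end{lemma}

\begin{lemma}[Deformation]\label{l:deform}
\leavevmode
\begin{itemize}
\item[(i)] A $1/4$-regular map can be deformed to a balanced map through $1/2$-regular maps with the same base point, while the norm on $\fg$ changes by a factor of at most $1.1$.
\item[(ii)] Let $\varphi$ be balanced, $1/2$-regular, and based at $p$. For $q$ near $p$ there is exactly one balanced map $\varphi_q$ near $\varphi$ which is based at $q$, and it depends smoothly on $q$. For $u\in T_pP$, the function $\xi_u(x)=\omega(\partial_u\varphi_q(x))$ and the mean $A_q$ satisfy
\begin{equation}\label{e:xi}
\xi_u=\omega(u)+O^*(r)|u|,\qquad \partial_uA_qY=O(|u||Y|).
\end{equation}
This family continues, through $1/2$-regular maps, along every path from $p$ of length at most $c$.
\end{itemize}
\end{lemma}

We call the continuation in (ii) \emph{transport}. By local uniqueness, any continuous family of balanced $1/2$-regular maps is obtained by transport. By the monodromy theorem and Lemma~\ref{l:loops}(ii), transport along a short path depends only on its equivalence class.

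\subsection{Proof of Lemma~\ref{l:reg}}
For $Y,Z\in\fg$, pulling back $d\omega$ gives
\begin{equation}\label{e:struct}
Y\alpha(Z)-Z\alpha(Y)=\alpha([Y,Z])+T(\alpha(Y),\alpha(Z)).
\end{equation}
Taking means, we get $|[Y,Z]|\le8|Y||Z|$ for every $1/2$-regular map, so Lemma~\ref{l:green} applies to $X$. We claim that for any smooth $\beta\colon X\to\mathrm{Hom}(\fg,V)$ with $\|\beta\|=O(1)$,
\begin{equation}\label{e:divcurl}
\dv\beta=0\ \text{ and }\ Y\beta(Z)-Z\beta(Y)=O(|Y||Z|)\quad\Longrightarrow\quad\Big\|\beta-\int_X\beta\Big\|=O^*(r).
\end{equation}
Indeed, with $\Delta=\sum_iY_i^2$ and $|Z|=1$,
\[\Delta\beta(Z)=\sum_iY_i\big(Y_i\beta(Z)-Z\beta(Y_i)\big)+\sum_i[Y_i,Z]\beta(Y_i)+Z\dv\beta.\]
Expanding $[Y_i,Z]$ in the basis $(Y_j)$ shows that the right side is the divergence of a form of size $O^*(1)$. The claim follows from Lemma~\ref{l:green}. By \eqref{e:struct} we may take $\beta=\alpha$. \qed

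\subsection{Proof of Lemma~\ref{l:unique}}
Subscripts refer to the two maps. By Lemma~\ref{l:exp},
\[\alpha_1(Y)=\alpha_0(Y)+Y\xi+O\big(|\xi|(|\alpha_0(Y)|+|Y\xi|)\big).\]
Thus $|Y\xi|=O(|Y|_0+|Y|_1)$, and the error term is $O(\|\xi\|(|Y|_0+|Y|_1))$. Taking means shows that the two norms agree up to a factor $1+O(\|\xi\|)$. Hence $\dv_1\beta=\dv_0(\beta S)$ for all $\beta$, where $S=1+O(\|\xi\|)$ is a constant endomorphism of $\fg$. Therefore
\[0=\dv_0(\alpha_1S-\alpha_0)=\Delta_0\xi+\dv_0\beta\quad\text{with}\quad\|\beta\|=O(\|\xi\|).\]
Since $\xi(e)=0$, Lemma~\ref{l:green} gives $\|\xi\|\le O^*(r)\|\xi\|$, so $\xi=0$. \qed

\subsection{Proof of Lemma~\ref{l:deform}}
Let $\varphi_0$ be the given map. In both parts it is $1/4$-regular, by Lemma~\ref{l:reg}. For $(\lambda,q)\in[0,1]\times P$ consider the equation
\begin{equation}\label{e:cont}
\dv(\alpha-\lambda\alpha_0)=0,\qquad\varphi(e)=q,
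\end{equation}
where $\alpha$ and $\dv$ belong to the unknown map $\varphi$. In (i) we start from $\varphi_0$ at $\lambda=1$ and decrease $\lambda$ to $0$ with $q$ fixed. In (ii) we keep $\lambda=0$ and move $q$. Call a solution \emph{admissible} if it is $1/2$-regular and its norm on $\fg$ is within a factor $1.1$ of that of $\varphi_0$.

\textbf{Step 1: The linearization.} Vary an admissible solution with velocity $\xi=\omega(\dot\varphi)$. By \eqref{e:var},
\begin{equation}\label{e:dot}
\dot\alpha=d\xi+T(\xi,\alpha),\qquad\dot A=\int_XT(\xi,\alpha).
\end{equation}
As in the previous proof, write the varying divergence as $\dv(\,\cdot\,S)$. Then $\dot S$ is linear in $\dot A$ and has size $O(\|\xi\|)$. The derivative of the first expression in \eqref{e:cont} is $\mathcal L\xi-\dot\lambda\dv\alpha_0$, where
\begin{equation}\label{e:L}
\mathcal L\xi=\Delta\xi+\dv\big(T(\xi,\alpha)+(\alpha-\lambda\alpha_0)\dot S\big).
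\end{equation}
If $\mathcal L\xi=\dv\beta$, then Lemma~\ref{l:green} gives $\|\xi-\xi(e)\|=O^*(r)(\|\xi\|+\|\beta\|)$, and hence
\begin{equation}\label{e:Lest}
\|\xi-\xi(e)\|=O^*(r)(|\xi(e)|+\|\beta\|).
\end{equation}
The map $\xi\mapsto(\Delta\xi,\xi(e))$ is an isomorphism from $C^{2,1/2}(X,V)$ to $C_0^{0,1/2}(X,V)\times V$, where the subscript denotes mean zero. The map $\xi\mapsto(\mathcal L\xi,\xi(e))$ is a compact perturbation of it, and is injective by \eqref{e:Lest}. So it too is an isomorphism.

The nonlinear expression in \eqref{e:cont} always has mean zero, because the measure on $X$ does not depend on $\varphi$. The implicit function theorem therefore gives a unique nearby solution for all nearby $(\lambda,q)$. By elliptic regularity it is smooth in all variables. The estimates \eqref{e:xi} follow from \eqref{e:Lest} and \eqref{e:dot}.

\textbf{Step 2: Continuation.} Along a curve of admissible solutions, \eqref{e:Lest} gives $\|\xi\|\le2|\dot q|+O^*(r)|\dot\lambda|$. By \eqref{e:dot}, the norm on $\fg$ changes in total by a factor $1+O(c)+O^*(r)<1.05$. By \eqref{e:struct} for $\varphi$ and for $\varphi_0$, we may apply \eqref{e:divcurl} to $\alpha-\lambda\alpha_0$. This gives
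\[\|\alpha-A\|\le\lambda\|\alpha_0-A_0\|+O^*(r)<1/3.\]
Both conditions for admissibility thus hold with room to spare.

In local coordinates \eqref{e:cont} is a semilinear elliptic system. The gradient of $\varphi$ is bounded, and its image and its metric on $\fg$ stay in compact sets. Interior $W^{2,p}$ and Schauder estimates make the solutions precompact in $C^\infty$. The curve of solutions therefore extends over the whole range of parameters. \qed

\section{Leaves}\label{s:leaves}
Let $\varphi\colon\Gamma\bs G\to P$ be $1/2$-regular and based at $p$. For $\gamma\in\Gamma$ with $|\log\gamma|\le c$, let $\iota(\gamma)$ be the loop equivalent to the closed curve $\varphi(\gamma^t)$, $0\le t\le1$. We say that $\varphi$ \emph{contains} these loops. By Lemma~\ref{l:loops}(i),
\begin{equation}\label{e:iota}
|\log\gamma|\le3|\iota(\gamma)|.
\end{equation}
Lemma~\ref{l:loops} also applies to $G$ with its Maurer--Cartan form, so the image of any short path from $e$ to $\gamma$ is equivalent to $\iota(\gamma)$. In particular the short loops contained in $\varphi$ are closed under concatenation. In a continuous family of maps, $\iota(\gamma)$ moves by continuation.

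\begin{definition}[Leaf]
The map $\varphi$ is \emph{spanned} by $z_1,\dots,z_m$ if $z_i=\iota(\gamma_i)$, where $\log\gamma_1,\dots,\log\gamma_m$ is a basis of $\fg$ whose first $i$ vectors span a subalgebra $\fg_i$ having $\fg_{i-1}$ as an ideal, for each $i$. A \emph{leaf} is a balanced $1/2$-regular map spanned by loops of length at most $3r$. It is \emph{full} if $\Gamma$ contains every $y\in G$ with $\varphi(y\,\cdot)=\varphi$. An \emph{$a$-leaf} is a full leaf which is spanned by loops of length at most $a$ and contains all loops of length at most $a$.
\end{definition}

We allow $m=0$. For a leaf, let $\Gamma_0$ be the group generated by the $\gamma_i$. By induction on $i$, every element of $G$ has the form $\gamma\gamma_1^{t_1}\cdots\gamma_m^{t_m}$ with $\gamma\in\Gamma_0$ and $t_i\in[0,1]$. By \eqref{e:iota}, both $\Gamma_0\bs G$ and $\Gamma\bs G$ have diameter at most $18dr$. Hence \emph{every leaf is $O^*(r)$-regular, with one and the same bound}.

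Since $\varphi$ is an immersion, the left translations preserving it form a discrete group. So any leaf can be made full by enlarging $\Gamma$. Transport is reversible and commutes with passing to finite covers, so it preserves fullness.

\begin{proposition}\label{p:leaf}
For each $p\in P$ and $0\le a\le2r$ there is an $a$-leaf based at $p$. It is unique up to an isomorphism of the pair $(G,\Gamma)$. Its dimension $m(p,a)$ is nondecreasing in $a$, and if $m(p,a)=m(p,a')$ then the $a$-leaf is also the $a'$-leaf.
\end{proposition}

Everything except existence is immediate from the following lemma.

\begin{lemma}[Comparison]\label{l:compare}
Let $\varphi\colon\Gamma\bs G\to P$ and $\varphi'\colon\Gamma'\bs G'\to P$ be leaves based at $p$. Suppose that $\varphi$ is spanned by loops contained in $\varphi'$. Then there is an injective homomorphism $\sigma\colon G\to G'$ with $\sigma(\Gamma_0)\subseteq\Gamma'$. If $\dim G=\dim G'$, or if $\alpha'$ is constant, then $\varphi=\varphi'\circ\sigma$.
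\end{lemma}

\begin{proof}
\textbf{Step 1: Lifting to a tube.} Let $E$ be the orthogonal complement of $A'\fg'$ in $V$, and put
\[\mathcal T=(\Gamma'\bs G')\times\{w\in E:|w|<c\},\qquad\Psi(x,w)=\exp_{\varphi'(x)}(w).\]
By Lemma~\ref{l:exp},
\begin{equation}\label{e:tube}
\Psi^*\omega(Y',w')=A'Y'+w'+\big(O^*(r)+O(|w|)\big)(|Y'|+|w'|).
\end{equation}
So $\Psi$ is a local diffeomorphism, and short paths from $p$ lift to short paths from $o=(e,0)$. The closed curve $\varphi(\gamma_i^t)$ is homotopic through short curves to the image of a closed curve in $\Gamma'\bs G'$. Its lift is therefore closed.

Let $G_i=\exp\fg_i$. We claim that $\varphi|_{G_i}$ has a lift $\tilde\varphi$ to $\mathcal T$ with $\tilde\varphi(e)=o$, whose image lies within distance $20ir$ of $o$ in the metric $|\Psi^*\omega|$. Assume this for $i-1$. Lifting the paths $\varphi(h\gamma_i^t)$, which have length at most $20r$, extends $\tilde\varphi$ to the slab $\{h\gamma_i^t:h\in G_{i-1},\,0\le t\le1\}$. On $G_{i-1}$, the maps $\tilde\varphi(\gamma_ih)$ and $\tilde\varphi(h)$ lift the same map and agree at $e$, so they are equal. We may thus extend $\tilde\varphi$ to $G_i$ by invariance under $\gamma_i$, which proves the claim.

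By uniqueness of lifts, $\tilde\varphi\colon G\to\mathcal T$ is $\Gamma_0$-invariant. Write it as $(\Gamma'F,w)$, where $F\colon G\to G'$ and $F(e)=e$. Then $F(\gamma h)=\sigma(\gamma)F(h)$ for a homomorphism $\sigma\colon\Gamma_0\to\Gamma'$, which we extend to $G$.

\textbf{Step 2: The homomorphism is almost isometric.} Let $\beta(Y)\in\fg'$ be the derivative of $F$ along $Y$ in the left-invariant frame. Since $\|w\|=O^*(r)$, equation \eqref{e:tube} gives
\[AY=A'\beta(Y)+Yw+O^*(r)|Y|.\]
Projecting to $E$ shows that $Yw$ is constant up to $O^*(r)|Y|$. It has mean zero on $\Gamma_0\bs G$, so $Yw=O^*(r)|Y|$ and $A'\beta(Y)=AY+O^*(r)|Y|$. Apply Lemma~\ref{l:loops}(i) in $G'$ to the path $F(\gamma^t)$. We obtain
\begin{equation}\label{e:sigma}
A'\sigma Y=AY+O^*(r)|Y|
\end{equation}
whenever $Y=\log\gamma$ with $\gamma\in\Gamma_0$ and $|Y|=O(dr)$. Every vector of length $1000dr$ lies within $100dr$ of such a $Y$. So $\|A'\sigma-A\|\le O^*(r)+\|A'\sigma-A\|/10$, and \eqref{e:sigma} holds for all $Y$. In particular $\sigma$ is injective.

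\textbf{Step 3: Equality.} Under either of the extra hypotheses, $\varphi'\circ\sigma$ is a balanced $1/2$-regular map on $\Gamma_0\bs G$. The element $F(h)^{-1}\sigma(h)$ depends only on $\Gamma_0h$, so it lies within $O^*(r)$ of $e$. Join $\tilde\varphi(h)$ to $(\Gamma'\sigma(h),0)$ by first shrinking $w$ linearly and then following the one-parameter subgroup through this element. Let $\xi(h)$ be the class $[\,\cdot\,]$ of the image of this short path under $\Psi$.

Then $\varphi'\circ\sigma=\exp_\varphi(\xi)$ and $\xi(e)=0$. The function $\xi$ is continuous on $\Gamma_0\bs G$, hence smooth by the inverse function theorem. Lemma~\ref{l:unique} finishes the proof.
\end{proof}

\subsection{Existence in Proposition~\ref{p:leaf}}
Among the leaves at $p$ spanned by loops of length at most $a$, choose a full one $\varphi$ of the largest dimension $m\le d$. Let it be spanned by $z_1,\dots,z_m$. Suppose that it is not an $a$-leaf, and let $z$ be a shortest loop which it does not contain, so that $0<|z|\le a$. We shall construct a leaf spanned by $z_1,\dots,z_m,z$, which is a contradiction.

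\textbf{Step 1: The monodromy is unipotent.} The transport of $\varphi$ along $z$ is a leaf at $p$ spanned by the loops $z_i^z$. By Lemma~\ref{l:loops}(iv), $z_i^z$ is equivalent to $z_i$ followed by a loop shorter than $z$. Hence $\varphi$ contains $z_i^z$. By Lemma~\ref{l:compare} the transported leaf is $\varphi\circ\sigma$ for an automorphism $\sigma$ of $G$, and $\sigma(\Gamma)=\Gamma$ because both leaves are full.

Its mean is $A\sigma$, so \eqref{e:xi} gives $\sigma=1+O(r)$. On $G/[G,G]$, the map $\sigma-1$ preserves a lattice and has all eigenvalues of modulus less than $1$. Its characteristic polynomial has integer coefficients, so all of these eigenvalues vanish. Thus $\sigma$ is unipotent on $G/[G,G]$, and hence on $\fg$.

\textbf{Step 2: Making the loop orthogonal to the leaf.} For $|Y|\le2|z|$, let $w(Y)$ be the class of the path $z$ followed by $\varphi(\exp tY)$, $0\le t\le1$. By Lemma~\ref{l:loops}(i), $w(Y)=z+AY+O^*(r)|z|$. Let $\Pi$ be the orthogonal projection onto $A\fg$. The continuous map $Y\mapsto Y-A^{-1}\Pi w(Y)$ sends the ball $|Y|\le2|z|$ to itself. By Brouwer's theorem there is $Y$ such that $w=w(Y)$ is orthogonal to $A\fg$.

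Put $y=\exp Y$ and $\tau(h)=\sigma(h)y$. The maps $\varphi(\sigma(\cdot)\exp tY)$ are balanced, so the transport of $\varphi$ along $w$ is $\varphi\circ\tau$. Write $\tau(h)=yU(h)$, where $U(h)=y^{-1}\sigma(h)y$. The automorphism $U$ agrees with $\sigma$ on $G/[G,G]$, so it is unipotent, and $U=1+O(r)$.

Suppose that $w=0$. Then $\varphi\circ\tau=\varphi$, so $AU=A$ and $U=1$. By fullness $y\in\Gamma$, and then $z=\iota(y^{-1})$, contrary to the choice of $z$. Hence $w\ne0$.

\textbf{Step 3: The mapping torus.} Let $U^s=\exp(s\log U)$, and let $G^+=G\times\mathbb R$ with the product
\[(h,s)(h',s')=(h\,U^{-s}(h'),s+s').\]
This group is nilpotent. The element $\zeta=(y,-1)$ acts by $\zeta(h,s)=(\tau(h),s-1)$, and it conjugates $G$ by $\sigma$. So $\Gamma$ and $\zeta$ generate a lattice $\Gamma^+$.

Let $\rho(s)=\exp_p(sw)$, and let $\varphi_s$ be the transport of $\varphi$ along $\rho$, for $s$ in a neighbourhood of $[0,1]$. Then $\varphi_1=\varphi_0\circ\tau$. At $s=1$ the curve $s\mapsto\varphi_{s-1}(y)$ passes through $\rho(1)$, with velocity $w+O^*(r)|w|$ by \eqref{e:xi}. Using a cutoff in a chart, modify $\rho$ on a very small interval around $1$ so that it agrees with this curve near $1$. We still have $\omega(\dot\rho)=w+O^*(r)|w|$, and $\rho|_{[0,1]}$ is still equivalent to $w$.

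For the modified path, uniqueness of transport gives $\varphi_s=\varphi_{s-1}\circ\tau$ for all $s$ near $1$. Hence $\psi(h,s)=\varphi_s(h)$, $0\le s\le1$, defines a smooth map on $\Gamma^+\bs G^+$. The left-invariant field $Z+t\partial_s$ of $G^+$ equals $U^{-s}Z+t\partial_s$ at $(h,s)$. By Lemma~\ref{l:reg} and \eqref{e:xi},
\[\omega(d\psi(Z+t\partial_s))=AZ+tw+O^*(r)(|Z|+|tw|).\]
As $w$ is nonzero and orthogonal to $A\fg$, the map $\psi$ is $O^*(r)$-regular, and its domain has diameter $O(dr)$.

\textbf{Step 4: Balancing.} Join $(e,0)$ to $(e,1)=\zeta^{-1}(y,0)$ along the second coordinate, and then continue to $\zeta^{-1}$ along $\zeta^{-1}(\exp((1-t)Y),0)$. The image of this path under $\psi$ is $\rho$ followed by the reverse of $\varphi(\exp tY)$, which is equivalent to $z$. So $\psi$ is spanned by $z_1,\dots,z_m,z$. The deformation of Lemma~\ref{l:deform}(i) does not change these loops, since the loops at $p$ form a discrete set. It produces the required leaf. \qed

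\section{Nilpotent structures on framed manifolds}\label{s:framed}
Let $(P,\omega)$ be as in Theorem~\ref{t:framed}. Put
\[\mu=\frac{r}{4(d+1)},\qquad b_j=r+(4j+2)\mu\quad(0\le j\le d).\]
The $d+1$ intervals $[b_j-2\mu,b_j+2\mu]$ tile $[r,2r]$. The function $m(p,\cdot)$ is monotone with values in $\{0,\dots,d\}$, so the sets
\[E_j=\{p:m(p,b_j-2\mu)=m(p,b_j+2\mu)\}\]
cover $P$. Let $\kappa$ be a sufficiently small absolute multiple of $1/d$, and let $\Omega_j$ be the open $\kappa$-neighbourhood of $E_j$. These sets always refer to the original coframe. Call a coframe $\hat\omega$ \emph{nearby} if $|\hat\omega-\omega|\le\kappa|\omega|$ and $\|\hat T\|\le2$.

\begin{lemma}[Stability]\label{l:stable}
Let $\hat\omega$ be nearby and let $q\in\Omega_j$. The $b_j$-leaf of $\hat\omega$ at $q$ is spanned by loops of length at most $b_j-\mu$, and it contains all loops of length at most $b_j+\mu$.
\end{lemma}

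\begin{proof}
Take $p\in E_j$ within distance $\kappa$ of $q$. By Proposition~\ref{p:leaf}, the $(b_j-2\mu)$-leaf of $\omega$ at $p$ is also its $(b_j+2\mu)$-leaf. Transport it to $q$. The result is $1/4$-regular for $\hat\omega$, so we may deform it to an $\hat\omega$-balanced map and then make it full.

By Lemma~\ref{l:loops}, continuation followed by equivalence matches the short $\omega$-loops at $p$ with the short $\hat\omega$-loops at $q$. This correspondence respects $\iota$, and it changes lengths by a factor $1+O(\kappa)$. For loops of length at most $3r$, the change is less than $\mu$.
\end{proof}

It follows that the transports of this leaf $\varphi_q$ along short paths are again $b_j$-leaves. So the $b_j$-leaves over $\Omega_j$ are locally a smooth family of maps on a fixed $X$.

Moreover, for each $h\in G$, the right translate $\varphi_q(\,\cdot\,h)$ is the $b_j$-leaf at $\varphi_q(h)$. If $h$ is joined to $e$ by a short path, it is the transport along the image of that path. Replacing $h$ by $\gamma h$ with $\gamma\in\Gamma$ only composes it with an automorphism of $(G,\Gamma)$.

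With $\xi_u$ as in Lemma~\ref{l:deform}, computed for $\hat\omega$, we define the \emph{average} of $\hat\omega$ on $\Omega_j$ by
\[\bar\omega(u)=\int_X\xi_u\qquad(u\in T_qP).\]
This is a smooth form, and it does not depend on the parametrization of the leaves.

\begin{lemma}[Averaging]\label{l:avg}
We have $|\bar\omega-\hat\omega|=O^*(r)|\hat\omega|$ and $\|\bar T\|\le\|\hat T\|+O^*(r)$. If $q(t)$ and $h(t)$ are smooth curves and the leaves $\varphi_{q(t)}$ lie in $\Omega_j$, then
\begin{equation}\label{e:inv}
\bar\omega\Big(\frac{d}{dt}\varphi_{q(t)}(h(t))\Big)=\bar\omega(\dot q)+A_q(h^{-1}\dot h).
\end{equation}
\end{lemma}

\begin{proof}
The first bound is \eqref{e:xi}. Locally $\bar\omega$ is the mean over $x\in X$ of the pullbacks of $\hat\omega$ under the maps $q\mapsto\varphi_q(x)$. Hence $d\bar\omega(u,u')=\int_X\hat T(\xi_u,\xi_{u'})$, and the second bound follows from \eqref{e:xi} too.

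The maps $\varphi_{q(t)}(\,\cdot\,h(t))$ form a smooth family of $b_j$-leaves with base points $\varphi_{q(t)}(h(t))$. By the definition of $\bar\omega$, the left side of \eqref{e:inv} is therefore
\[\int_X\big(\xi_{\dot q}+\alpha(h^{-1}\dot h)\big)(xh)\,dx.\]
This equals the right side because the measure on $X$ is right-invariant.
\end{proof}

\subsection{Proof of Theorem~\ref{t:framed}}
\textbf{Step 1: The coframe.} Choose smooth functions $\chi_j\colon P\to[0,1]$, supported in $\Omega_j$ and equal to $1$ within distance $\kappa/2$ of $E_j$, with $|d\chi_j|=O(1/\kappa)$. To do so canonically, take a piecewise linear function of the distance to $E_j$, and average its values at $\exp_p(v)$ against a smooth radial bump supported in $|v|\le\kappa/10$. The result is smooth because $\exp_p$ is a local diffeomorphism, and Lemma~\ref{l:exp} gives the gradient bound.

Set $\omega_{d+1}=\omega$. For $j=d,d-1,\dots,0$ put
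\[\omega_j=\omega_{j+1}+\chi_j(\bar\omega_{j+1}-\omega_{j+1}),\]
where $\bar\omega_{j+1}$ is the average of $\omega_{j+1}$ over its own $b_j$-leaves. We have
\[d\omega_j=(1-\chi_j)\,d\omega_{j+1}+\chi_j\,d\bar\omega_{j+1}+d\chi_j\wedge(\bar\omega_{j+1}-\omega_{j+1}).\]
By Lemma~\ref{l:avg}, as long as the coframes are nearby, each step changes the coframe by $O^*(r)$ and increases $\|T\|$ by at most $O^*(r)$. The implied constants are the same at every step, so the errors add. Thus all of the coframes are nearby, and $\omega'=\omega_0$ satisfies (i).

\textbf{Step 2: The sheaves.} Fix $j$, and let $\varphi_q$ denote the $b_j$-leaves of $\omega_{j+1}$. Let $W_j$ be the union of the images of those based at distance less than $\kappa/4$ from $E_j$. This set contains $E_j$. It is open, because $q\mapsto\varphi_q(h)$ is a local diffeomorphism by \eqref{e:xi}. It contains the leaf at each of its points, and on it $\omega_j=\bar\omega_{j+1}$.

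For $h$ near $e$, uniqueness of transport gives $\varphi_{\varphi_q(h)}=\varphi_q(\,\cdot\,h)$. So $h\cdot q=\varphi_q(h)$ is a locally free local action of $G$, and it preserves $\omega_j$ by \eqref{e:inv}. Let $\fn_j$ be its sheaf of generating vector fields. The orbits of $\fn_j$ are the images of the leaves.

These are embedded. Indeed, if $\varphi_q(h_1)=\varphi_q(h_2)$, then the two right translates are $b_j$-leaves at the same point and so differ by an automorphism $\sigma$. Thus $\varphi_q$ is invariant under $\tau(h)=\sigma(hh_1^{-1})h_2$. By \eqref{e:inv}, $\varphi_q^*\omega_j$ is the constant $A_q$. So the differential of $\tau$ is the identity, and $\tau$ is a left translation. By fullness $h_2\in\Gamma h_1$.

\textbf{Step 3: Later steps change nothing on $W_j$.} We show by descending induction that $\omega_i=\omega_j$ on $W_j$ for all $i\le j$. Let $i<j$, assume this for $i+1$, and let $q\in W_j\cap\Omega_i$. The pullback of $\omega_{i+1}$ by $\varphi_q$ is constant, so $\varphi_q$ is a leaf of $\omega_{i+1}$.

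An $\omega_{i+1}$-loop of length at most $b_j$ is equivalent to an $\omega_{j+1}$-loop of length at most $b_j+\mu$. By Lemma~\ref{l:stable} it is contained in $\varphi_q$. Lemma~\ref{l:compare} now shows that the $b_i$-leaf of $\omega_{i+1}$ at $q$ is $\varphi_q\circ\sigma$ for some homomorphism $\sigma$.

For $q'$ near $q$, the maps $\varphi_{q'}\circ\sigma$ also pull $\omega_{i+1}$ back to a constant. So they are balanced, and they are the transports of this leaf. By \eqref{e:inv}, their variation $\xi_u$ is the constant $\omega_{i+1}(u)$. Hence $\bar\omega_{i+1}=\omega_{i+1}$ at $q$, which completes the induction. It follows that $\fn_j$ preserves $\omega'$. The same description of the $b_i$-leaves gives $\fn_i\subseteq\fn_j$ on $W_i\cap W_j$. This proves (ii).

\textbf{Step 4: Loops and naturality.} Let $z$ be an $\omega'$-loop at $q\in W_j$ with $|z|\le r$. As in Step 3 it is contained in $\varphi_q$, say $z=\iota(\gamma)$. The curve $\varphi_q(\gamma^t)$ has constant $\omega'$-velocity, so
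\begin{equation}\label{e:exact}
z=A_q\log\gamma.
\end{equation}
For the same reason $A_{q'}\log\gamma$ is a loop at each $q'$ near $q$. So $X_z$ is the section of $\fn_j$ generated by $\log\gamma$, which is (iii).

No choices were made in the construction, and this gives the first part of (iv). For the second, suppose that the flow of a vector field $B$ consists of such diffeomorphisms and that $\omega_{j+1}(B)$ is constant. The flow carries leaves to leaves, so $\xi_B$ equals this constant. Hence $\omega_j(B)=\omega_{j+1}(B)$. \qed

\subsection{Two supplements}
Let $\sys(p)$ be the length of the shortest nonzero $\omega'$-loop at $p$.

\begin{lemma}\label{l:central}
Let $z,z'$ be $\omega'$-loops at $p$ of length at most $r$, with $|z|\le3\sys(p)$. Then $X_z$ and $X_{z'}$ commute. The additive group generated by all such $X_z$ is discrete.
\end{lemma}

\begin{proof}
Write $z=A_p\log\gamma$ and $z'=A_p\log\gamma'$ as in \eqref{e:exact}. The vector $A_p\log[\gamma,\gamma']$ is a loop of length $O(|z||z'|)<\sys(p)$, so it vanishes. Thus $\gamma$ and $\gamma'$ commute, and hence so do their logarithms. Integer combinations of the various $\log\gamma$ therefore lie in the discrete set $\log\Gamma$.
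\end{proof}

\begin{lemma}\label{l:smooth}
Suppose that the iterated derivatives of $T$ along unit constant vector fields are bounded, for each order. Write $\omega'=\Xi\omega$ with $\Xi\colon P\to\mathrm{GL}(V)$. Then the iterated derivatives of $\Xi$ are bounded in terms of $d$, the order, and these bounds.
\end{lemma}

\begin{proof}
It suffices to treat one of the $d+1$ steps, since the hypothesis then passes to the new coframe. Use exponential coordinates on balls of radius $c$, centred at arbitrary points of $P$ and of $G$. In these coordinates the coframe and the left-invariant fields have bounded derivatives of all orders. This bounds the derivatives of $\chi_j$. Interior estimates for the equation $\dv\alpha=0$ bound all derivatives of $\alpha$ along $X$.

Let $u$ be a unit constant field, and let $D$ be a product of $k$ such fields acting on the base point $q$. We bound $D\xi_u$ and its derivatives along $X$ by induction on $k$. We have $\mathcal L\xi_u=0$, with $\mathcal L$ given by \eqref{e:L} for $\lambda=0$. Applying $D$ and using \eqref{e:dot} gives $\mathcal L(D\xi_u)=\dv\beta$.

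Here $\beta$ is built from derivatives of $T$, from $\alpha$, and from derivatives of the functions $\xi_{u'}$ of order less than $k$ in $q$. So $\beta$ and its derivatives along $X$ are bounded. Since $|D\xi_u(e)|\le1$, the estimate \eqref{e:Lest} bounds $D\xi_u$, and interior estimates then bound its derivatives along $X$. Integrating over $X$ proves the lemma.
\end{proof}

\section{Application to Riemannian manifolds}\label{s:riem}
We use two standard facts about a complete manifold $(M,g)$ with $|\sec|\le1$.
\begin{itemize}
\item (Smoothing \cite{Shi89, Ron96, Kap05}.) For each $\eta>0$ there is a metric $g_1$ with $e^{-\eta}g\le g_1\le e^\eta g$ and $|\sec_{g_1}|\le2$. Each covariant derivative of its curvature is bounded in terms of $n$, $\eta$, and the order.
\item (Short loops have no torsion \cite[Section 4]{CGT82}.) No iterate of a nonconstant geodesic loop at $x$ is null-homotopic through closed curves at $x$ of length at most $1/10$.
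\end{itemize}

\subsection{Proof of Theorem~\ref{t:main}}
\textbf{Step 1: The metric.} Take $g_1$ as above with $\eta=\delta/4$. Let $\pi\colon P\to M$ be its orthonormal frame bundle, which has dimension $d=n(n+1)/2$. The solder form $\theta$ and the connection form $\varpi$ give a coframe with values in $\mathbb R^n\oplus\mathfrak{so}(n)$, where $\mathfrak{so}(n)$ has the Hilbert--Schmidt norm. By the structure equations there is $\Lambda=n^{O(1)}$, $\Lambda\ge1$, such that $\omega=\Lambda(\theta,\varpi)$ has $\|T\|\le1$.

Apply Theorem~\ref{t:framed} with $r=\delta n^{-C_1}$, where $C_1$ is a large absolute constant, and write $\omega'=\Lambda(\theta',\varpi')$. By part (iv) of that theorem, $\omega'$ is $\mathrm O(n)$-equivariant and agrees with $\omega$ on vertical vectors. So $|\theta'|^2=\pi^*g'$ for a metric $g'$ on $M$, and $\theta'$ identifies $P$ with the orthonormal frame bundle of $g'$.

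Evaluating on horizontal vectors gives $g'=(1+O^*(r))g_1$. By Lemma~\ref{l:smooth}, the coefficients of $g'$ have bounded derivatives of all orders in normal coordinates for $g_1$. This proves (i).

\textbf{Step 2: The Killing structure.} A section of $\fn_j$ preserves $\omega'$. It therefore commutes with the vertical constant fields and preserves $\theta'$, so it is locally the natural lift of a Killing field of $g'$. As $\fn_j$ is $\mathrm O(n)$-invariant, it descends to a locally constant sheaf on $M_j=\pi(W_j)$.

Let $L=\Gamma\bs G$ be an orbit in $W_j$, and let $H\le\mathrm O(n)$ be its stabilizer. Since $\mathrm O(n)$ permutes the orbits, $\pi(L)=L/H$ is a compact submanifold. Its diameter is $O(dr)\le\delta$. A small tubular neighbourhood of it is invariant. On the universal cover of this neighbourhood the Killing fields are complete, since they have constant speed along their flow lines and these project into compact orbits. So they integrate to an action of $G$.

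An element of $\Gamma$ moves a lift of the base frame of $L$ to another lift of that frame. It therefore acts as the deck transformation given by its image under $\pi_1(L)\to\pi_1(L/H)$. This homomorphism has image of finite index, because $H$ is compact. We have verified Definition~\ref{d:N} and (ii).

\textbf{Step 3: Closed curves.} Let $\beta$ be a closed curve at $x$ of length at most $2\eps$. Its horizontal lift from a frame $p$ ends at $pk$ for some $k\in\mathrm O(n)$. Put $Q=\lceil100\Lambda\sqrt n/r\rceil$. Apply Dirichlet's theorem to the rotation angles of $k^2$. It gives $1\le l\le2Q^{n/2}$ and $B\in\mathfrak{so}(n)$ with $k^l=\exp B$ and $|B|\le2\pi\sqrt n/Q$.

The horizontal lift of $\beta^l$, followed by a vertical path back to $p$, is a closed curve of length at most
\[\Lambda\big(8Q^{n/2}\eps+2\pi\sqrt n/Q\big)\le r/5,\]
provided that $\eps=(\delta/n)^{Cn}$ with $C$ large. Through closed curves of length $O(r)$, it is homotopic to an $\omega'$-loop $z$ with $|z|<r/2$. This loop lies in the orbit of $p$ by Theorem~\ref{t:framed}(iii). Projecting the homotopy to $M$ proves (iii).

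If $\inj_g(x)\le\eps$, then we may take $\beta$ to be a nonconstant geodesic loop, since the conjugate radius is at least $\pi$. As short loops have no torsion, $z\ne0$. Thus
\begin{equation}\label{e:thin}
\inj_g(\pi(p))\le\eps\quad\Longrightarrow\quad\sys(p)<r/2.
\end{equation}

\textbf{Step 4: The F-structure.} All loops now refer to $\omega'$. For $0<a\le r/2$, let $P_a$ be the set of $p$ such that $\sys(p)<a<2\sys(p)$ and no loop at $p$ has length exactly $a$. These sets are open and $\mathrm O(n)$-invariant, and they cover $\{\sys<r/2\}$. The nonzero loops of length less than $a$ form an $\mathrm O(n)$-equivariant covering space of $P_a$ with finite fibres. It descends to a covering space of $\pi(P_a)$.

Let $z$ be one of these loops. The flow line of $X_z$ is the closed curve $z$ itself, and along it $|z|\le3\sys$. Let $z'$ be a loop of length at most $r/2$ at a point of this curve, and continue it along the curve. By Lemma~\ref{l:central}, $X_z$ commutes with $X_{z'}$. Since $X_z$ preserves $\omega'$, the vector $\omega'(X_{z'})$ is constant along the curve. So the loops of length at most $r/2$ are the same vectors at all points of the curve. In particular the flow of $X_z$ preserves every $P_{a'}$, and our covering space has trivial monodromy along its flow lines.

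Over a component of $\pi(P_a)$, pass to the finite normal cover given by the kernel of the monodromy. There the $X_z$ descend to globally defined commuting Killing fields with flows of period $1$, and the deck group permutes them. By Lemma~\ref{l:central}, their real span modulo their integer span is a torus, which acts with finite kernel.

None of these fields vanishes anywhere. Otherwise the loop $z$ would be vertical, which would give $B\in\mathfrak{so}(n)$ with $0<|B|<1$ and $\exp B=1$. Finally, for $a\le a'$, the fields belonging to $a$ are among those belonging to $a'$ on $\pi(P_a)\cap\pi(P_{a'})$. We have verified Definition~\ref{d:F}. By \eqref{e:thin} and Theorem~\ref{t:framed}(iii), this proves (iv). \qed

\appendix

\section{Auxiliary lemmas}\label{s:aux}
The first two lemmas are standard (compare \cite{BK81, GMR90}). We include proofs to show that the constants are absolute. In both, $(P,\omega)$ is a framed manifold with $\|T\|\le8$, and velocities are measured by $\omega$.

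\begin{lemma}\label{l:exp}
Let $|v|\le1$. If $p$ moves with velocity $u$ and $v$ moves with velocity $w$, then $\exp_p(v)$ moves with velocity $u+w+O(|v|(|u|+|w|))$.
\end{lemma}

\begin{proof}
By \eqref{e:var}, the velocity $b(s)$ of $\exp_p(sv)$ satisfies $b'=w+T(v,b)$ and $b(0)=u$. Apply Gronwall's inequality.
\end{proof}

\begin{lemma}\label{l:loops}
The following hold if $c$ is small enough.
\begin{itemize}
\item[(i)] If a path $\beta$ has length $\ell\le10c$, then $[\beta]$ is defined and equals $\int_\beta\omega+O(\ell^2)$.
\item[(ii)] Paths which are homotopic with fixed endpoints through paths of length at most $10c$ are equivalent. Equivalent paths of length at most $\ell$ are homotopic through paths of length $O(\ell)$. Thus for short paths, equivalence respects concatenation and is the same for two coframes whose metrics agree within a factor of $2$.
\item[(iii)] The loops at $p$ of length at most $c$ form a finite set. Such a loop $z$ continues uniquely along any path $\beta$ of length $\ell\le c$, and $z^\beta=z+O(\ell|z|)$.
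\item[(iv)] If $z$ and $w$ are short loops at $p$, then $w^z$ is equivalent to $w$ followed by a loop of length $O(|z||w|)$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{l:exp}, $\exp_p^*\omega=(1+O(|v|))\,dv$. So $\exp_p$ is a local diffeomorphism on the ball of radius $100c$, and a path of length $\ell\le10c$ lifts to a path of length at most $2\ell$. This gives (i). Homotopies lift in the same way, and two lifts with the same endpoint can be joined by a linear homotopy. This gives (ii).

Finiteness and local continuation in (iii) follow from the inverse and implicit function theorems. Differentiating $\exp_p(z)=p$ by Lemma~\ref{l:exp} gives $|\dot z|=O(|z||\dot p|)$, and (iii) follows. For (iv), the image under $\exp_p$ of the segment from $w$ to $w^z$ is a closed curve of length $O(|z||w|)$. The path $w$ followed by this curve is equivalent to $w^z$.
\end{proof}

\begin{lemma}\label{l:green}
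Let $X$ be a nilmanifold of dimension at most $d$, with a left-invariant metric such that $|[Y,Z]|\le8|Y||Z|$ and with diameter $D=O^*(r)$. If $f\in C^2(X,V)$ and $\Delta f=\dv\beta$, then
\[\Big\|f-\int_Xf\Big\|=O^*(D)\|\beta\|.\]
\end{lemma}

\begin{proof}
Since $G$ is unimodular, $\Delta=\sum_iY_i^2$ is the Laplace--Beltrami operator. The Ricci curvature is at least $-O(d)$. For $t\le1$, the Li--Yau inequality \cite{LY86} for the heat kernel $k_t(x,y)$ states that
\[\frac{|\nabla k_t|^2}{k_t}\le2\partial_tk_t+\frac{K^2}{t}k_t,\qquad K=d^{O(1)},\]
where the gradient may be taken in either variable. Integrating in $y$ and applying the Cauchy--Schwarz inequality gives $\int|\nabla k_t|\,dy\le Kt^{-1/2}$. Hence
\[\|\nabla e^{t\Delta}f\|\le Kt^{-1/2}\|f\|\quad\text{and}\quad\|e^{t\Delta}\dv\beta\|\le Kt^{-1/2}\|\beta\|.\]
We may assume that $f$ has mean zero. For $t_0=(2KD)^2\le1$, the first bound gives $\|e^{t_0\Delta}f\|\le\|f\|/2$. Since $f=e^{t_0\Delta}f-\int_0^{t_0}e^{t\Delta}\dv\beta\,dt$, the second bound gives $\|f\|\le8K^2D\|\beta\|$.
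\end{proof}

\end{document}
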